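# Lifting formulas to generic points: Tarski's problem for acylindrically hyperbolic groups, and a stable Tarski monster

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every torsion-free acylindrically hyperbolic group $G$ is an elementary subgroup of $G*\mathbb Z$. We also prove that small cancellation quotients of a torsion-free hyperbolic group preserve any prescribed first-order formula. It follows that acylindrical hyperbolicity is not preserved by elementary equivalence of finitely generated groups, which answers a question of Osin. The example is an infinite, finitely generated, simple group with stable theory.

## 1. Introduction

We write $G\prec H$ if $G$ is an elementary subgroup of $H$.

### Previous results

Kharlampovich–Myasnikov [KM2] and Sela [S1] solved Tarski's problem by proving $F_m\prec F_n$ for $2\le m\le n$. Sela extended this theory to torsion-free hyperbolic groups [S2] and to free products [S4].

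For an acylindrically hyperbolic group $G$ with no nontrivial finite normal subgroup, André and Fruchter [AF] proved that $\exists\forall\exists$-formulas with parameters pass from $G$ to $G*\mathbb Z$. Whether $G\prec G*\mathbb Z$ remained open.

Osin asked whether acylindrical hyperbolicity is preserved by elementary equivalence among finitely generated groups [AF, Question 10.3]. Coulon, Fournier-Facio and Ho [CFH] showed that the *two-quantifier* theory does not detect it. They also proved that few-relator random quotients of non-elementary torsion-free hyperbolic groups preserve *one-quantifier* formulas. Preservation of all sentences is Knight's conjecture. For quotients of free groups it has been treated by Kharlampovich–Miasnikov–Sklinos [KMS] and by Massalha.

### New results

In the torsion-free case we remove all these restrictions on quantifiers. Groups with torsion are not treated.

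**Theorem A.** *If $G$ is torsion-free and acylindrically hyperbolic, then $G\prec G*F_n$ for $1\le n\le\aleph_0$.*

Fix a word metric on a hyperbolic group $\Gamma$. The *overlap* of segments $[a,b]$ and $[c,d]$ is $\frac12|d(a,c)+d(b,d)-d(a,d)-d(b,c)|$. Call $R_1,\dots,R_k\in\Gamma$ *$\varepsilon$-generic* if, for some $L\ge1/\varepsilon$, their lengths lie in $[L,2L]$ and the overlap of $[1,R_i]$ with $g[1,R_j]$ is at most $\varepsilon L$ unless $i=j$ and $g=1$.

**Theorem B.** *Let $\Gamma$ be a non-elementary torsion-free hyperbolic group, let $k\ge1$, and let $\varphi$ be a sentence with parameters that is true in $\Gamma$. There is $\varepsilon>0$ such that $\varphi$ is true in $\Gamma/\langle\!\langle R_1,\dots,R_k\rangle\!\rangle$ whenever $R_1,\dots,R_k$ are $\varepsilon$-generic.*

The hypothesis is the usual small cancellation property of $k$ long random words. So Theorem B is the few-relator Knight conjecture, with parameters, over every such $\Gamma$.

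**Theorem C.** *Every non-elementary torsion-free hyperbolic group has a non-abelian simple quotient $G$ such that:*

1. *every proper nontrivial subgroup of $G$ is infinite cyclic;*
2. *$G\prec G*\mathbb Z$;*
3. *the theory of $G$ is stable.*

The group $G*\mathbb Z$ is acylindrically hyperbolic. The group $G$ is not, since it has no non-abelian free subgroup. **So Osin's question has a negative answer.** To my knowledge, $G$ is also the first infinite finitely generated simple stable group. It has property (T) if the initial group does.

### Method

We use the idea of the implicit function theorem of Kharlampovich and Myasnikov [KM1], which extends Merzlyakov's theorem. One tests a statement on generic solutions, built from Merzlyakov words and large Dehn twists. One then cuts the witness into pieces and lifts it to a formal solution. They lift equations and inequations, and Proposition 7.1 lifts arbitrary formulas.

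The new step is to make all cuts at once, in an asymptotic cone, while keeping the entire point stabilizer fixed. This gives a back-and-forth system that can halve the length of an element without changing its type. A shortest-witness argument, in the spirit of Rips and Sela, then replaces quantifier elimination. The solution of Tarski's problem is not used, except through Sela's stability theorem in Theorem C(3).

## 2. Tame groups and their trees

We work in a $\mathfrak c^+$-saturated nonstandard universe, where $\mathfrak c=2^{\aleph_0}$. Thus a family of at most $\mathfrak c$ internal conditions, in at most $\mathfrak c$ unknowns, has a solution if each finite subfamily does. We write $a=O(b)$ if $a/b$ is bounded by a standard number, and $a\ll b$ if it is infinitesimal. Formulas, finite sets and products are standard unless called internal. Arcs are nondegenerate.

Let an internal torsion-free group $\mathbb G$ act on an internal connected graph $X$ with base vertex $o$. Put $|g|=d(o,go)$. For loxodromic $g$, let $E(g)$ be the stabilizer of its pair of endpoints. Its *axis* is a $(1,O(\lambda))$-quasigeodesic joining them. For $\lambda\ge1$, call $\mathbb G$ **$\lambda$-tame** if the following hold.

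* **(T1)** $X$ is $O(\lambda)$-hyperbolic and $\mathbb Go$ is $O(\lambda)$-dense.
* **(T2)** Each $E(g)$ is internally infinite cyclic. There are a loxodromic $c$ and an element $b\notin E(c)$, both of length $O(\lambda)$.
* **(T3)** Suppose $d(x,y)\gg\lambda$. Every $g\neq1$ moving $x$ and $y$ by $O(\lambda)$ is loxodromic, with $x,y$ within $O(\lambda)$ of its axis. Any two such elements commute.

We use a standard fact of hyperbolic geometry. Suppose $g$ moves $x,y$ by $O(r)$, where $r\ge\lambda$. After end segments of length $O(r)$ are deleted, $g$ acts on $[x,y]$ as a translation by some $\tau(g)$, up to an error $O(\lambda)$. The function $\tau$ is additive up to $O(\lambda)$. If $|\tau(g)|$ exceeds a fixed multiple of the hyperbolicity constant, then $g$ is loxodromic and its axis is $O(\lambda)$-close to the remaining segment.

**Lemma 2.1.** *(T3) remains true with any $r\ge\lambda$ in place of $\lambda$. This does not require density of the orbit.*

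*Proof.* If $|\tau(g)|\gg\lambda$, use the fact above. Otherwise apply (T3) to the shortened segment. Given two such elements $g,h$, the commutator $w=[g,h]$ and its conjugates by $g$ and $h$ have $\tau=O(\lambda)$, so they commute. If $w\ne1$, then $g,h\in E(w)$, which is cyclic. This is a contradiction. ∎

Let $G$ be torsion-free and acylindrically hyperbolic. It has a hyperbolic Cayley graph on which it acts acylindrically and non-elementarily [Os, Theorem 1.2]. If $G$ is hyperbolic we use a finite generating set. Let $F(Z)$ be free on a countably infinite set $Z$.

**Lemma 2.2.** *The group ${}^*G$ is $1$-tame. For a positive hyperinteger $\mu$, the group $\mathbb F={}^*(G*F(Z))$ is $\mu$-tame when each $Z$-edge of its Cayley graph is subdivided into $\mu$ edges.*

*Proof.* Both graphs are hyperbolic with standard constants. The second action is also acylindrical with standard constants. Indeed, suppose $g$ moves two distant points $x,y$ by at most $\epsilon$. If $[x,y]$ contains an interior point $w$ of a $Z$-edge, at distance more than $2\epsilon$ from its ends, then $gw$ is a cut point on $[x,y]$ within $\epsilon$ of $w$. There are boundedly many possibilities for $gw$, and each determines $g$. Otherwise the middle of $[x,y]$ lies in one copy of the graph of $G$. Then $g$ preserves that copy, and acylindricity of $G$ applies.

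In an acylindrical action, each $E(g)$ is virtually cyclic, there are no parabolics, and the stable lengths of loxodromics are bounded away from $0$ (see [Os]). This gives (T2). By Lemma 2.1 it suffices to check (T3) with $\lambda=1$.

If $g$ were elliptic, all its standard powers would move the middle of $[x,y]$ by a uniformly bounded amount, contradicting acylindricity. So $g$ is loxodromic. A standard power of it has large stable length, so $x,y$ are at bounded distance from its axis. For two such elements, the commutators $[g,h^j]$, $j\in\mathbb N$, move the middle by a uniformly bounded amount. Two of them coincide, so $g\in E(h)$. ∎

Until Theorem 5.4, fix a $\lambda$-tame group and a scale $\mu\gg\lambda$. Put
$$M=M_\mu=\{g:|g|=O(\mu)\},\qquad V=\{g:|g|\ll\mu\},\qquad \ell(g)=\operatorname{st}(|g|/\mu).$$
The asymptotic cone $T=M/V$, with metric $\ell(g^{-1}h)$, is an $\mathbb R$-tree. The group $M$ acts transitively on it, and $V$ is the stabilizer of the base point $o$.

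The translation length $\|g\|$ in $T$ is the standard part of the stable length divided by $\mu$. It is therefore invariant under conjugacy in $\mathbb G$. If $\|g\|>0$, every root of $g$ lies in $M$, since it has the same axis.

**Lemma 2.3.**

1. *If $g\ne1$ fixes an arc of $T$, its fixed set is a line, called* periodic. *Distinct periodic lines share no arc. The element $c$ fixes a periodic line $L$ through $o$, and $bL\ne L$.*
2. *The stabilizer $C$ of a periodic line through $o$ is abelian and equals $(C\cap V)\times\mathbb R$. The first factor fixes the line and the second acts by translations. No element of $M$ flips an arc.*
3. *Elements of $V$ that are conjugate in $\mathbb G$ are conjugate in $V$.*
4. *If nontrivial elements move both ends of an arc by arbitrarily small amounts, the arc is periodic, that is, lies in a periodic line.*

*Proof.* (1) By Lemma 2.1, $g$ is loxodromic and its fixed set is the image of its axis. Elements fixing a common arc commute, so they have the same axis. Applying (T3) to $o$ and its projection shows that $o$ is $O(\lambda)$-close to the axis of $c$. Finally, $b\notin E(c)$ gives $bL\ne L$.

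(2) We have $C=E(g)\cap M$. Let $a$ generate $E(g)$; its stable length is $\ll\mu$. The elements $a^n\in M$ with $n$ divisible by every standard positive integer form a $\mathbb Q$-vector space. This space surjects onto the group $\mathbb R$ of translations, and the surjection splits. An element flipping an arc would have a nontrivial square fixing it, so it would reflect a periodic line.

(3) Suppose $1\ne v\in V$ and $g^{-1}vg\in V$, with $g\notin V$. By Lemma 2.1, the distances from $o$ and $go$ to the axis of $v$ are $\ll\mu$. So $v^ng\in V$ for some hyperinteger $n$.

(4) By saturation, some nontrivial element fixes both ends. ∎

## 3. Convex subgroups and similarities

A subgroup $A$ with $V\le A\le M$ is **convex** if $Ao$ is a subtree. In that case $gAo$ meets $Ao$ only if $g\in A$. An **$A$-arc** is an arc in a translate of $Ao$. Subarcs and finite concatenations of $A$-arcs are $A$-arcs.

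A *frame* on a subtree $Y$ is a choice of elements $g_y\in M$ with $g_yo=y$, for $y\in Y$. Its **pieces** are the elements $p(y,z)=g_y^{-1}g_z$. An arc $[o,uo]$ is always framed with $g_o=1$ and $g_{uo}=u$.

For a family $\mathcal Y$ of subtrees, let $A[\mathcal Y]$ be generated by $A$ and all their pieces. This group is convex, and it does not change if the subtrees are translated or reframed. We abbreviate $A[\{[o,uo]\}]$ to $A[u]$. A convex subgroup is **small** if it is $V[\mathcal Y]$ for a countable family of arcs, called its *generating arcs*.

**Lemma 3.1.** *The group $A[\mathcal Y]$ is presented over $A$ by the pieces and those relations of the following forms that hold in $M$:*

* **(P0)** $p(y,z)p(z,w)=p(y,w)$;
* **(P1)** $p=a$, *with $a\in A$;*
* **(P2)** $p=vqv'$, *with $p,q$ pieces outside $A$ and $v,v'\in V$.*

*Every element is a product of pieces and elements of $A$ whose lengths add up to its length.*

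*Proof.* In the presented group, call the elements of $A$ and the elements $vpv'$ *letters*. By convexity and (P0), a letter $w$ splits into two letters at any point of $[o,wo]$. If a product of two letters equals $v\in V$ in $M$, this also holds in the presented group, by (P1) or (P2).

Take a product of letters whose lengths add, and multiply it by one more letter. Split the last two letters at the end of their cancellation in $T$. Replace the cancelling parts by an element of $V$ and absorb it into a neighbor. Either the resulting path is geodesic, or the last old letter has disappeared and we continue by induction.

So every element of the presented group is a product of letters whose lengths add. If it is trivial in $M$, all these letters lie in $V$, and it is trivial in the presented group. ∎

For real $t>0$, a **$t$-similarity** is an isomorphism $f:A\to A'$ between small convex subgroups that is the identity on $V$ and satisfies $\ell(f(a))=t\,\ell(a)$. Its inverse is a $1/t$-similarity.

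**Lemma 3.2.** *Let $f:A\to A'$ be a $t$-similarity. Suppose framed families $\mathcal Y,\mathcal Y'$ correspond under homotheties of ratio $t$, and $A[\mathcal Y]$ is small. If the relations (P1) and (P2) on the two sides correspond under $f$, then $f$ extends to a $t$-similarity $A[\mathcal Y]\to A'[\mathcal Y']$ matching the pieces.*

*Proof.* The presentations give an isomorphism. By the last assertion of Lemma 3.1, it multiplies lengths by at most $t$, and its inverse by at most $1/t$. ∎

A family $(e_i)$ in $M\setminus V$ is **generic** if $g[o,e_io]$ and $[o,e_jo]$ share an arc only when $i=j$ and $g=1$. It is **generic over $A$** if, in addition, these arcs contain no $A$-arc. Lemma 3.1 then gives
$$A[e]=A*F(\Omega),\tag{3.1}$$
where $\Omega$ consists of the frame elements other than $1$. By Lemma 3.2, two finite families generic over a small $A$, with the same lengths, are related by a $1$-similarity fixing $A$.

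**Lemma 3.3.** *Over any small $A$ there are finite generic families with prescribed positive lengths. They can be chosen in the internal subgroup generated by any pair $b,c$ as in (T2).*

*Proof.* Given $\eta>0$ and finitely many lengths, realize these lengths by Merzlyakov words $c^{n_1}bc^{n_2}b\cdots c^{n_m}$. Choose the positive numbers $\ell(c^{n_i})$, over all the words, distinct and less than $\eta/4$.

By Lemma 2.3(1), the corresponding paths are geodesics whose maximal periodic subarcs are exactly those given by the powers of $c$. An overlap of length $\eta$ contains two consecutive such subarcs in its interior. Their lengths force the overlapping element to preserve both. It then fixes arcs of two different periodic lines, so it is trivial.

Upper bounds on overlaps are internal conditions. Saturation therefore gives a generic family with $\aleph_1$ members of each prescribed length. Translates of different members meet a given arc in subarcs with disjoint interiors. Hence only countably many members contain $A$-arcs. Discard those. ∎

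## 4. Periodic lines and surfaces

A **surface tree** is a subtree $Y$, invariant under a subgroup $Q\cong\pi_1\Sigma$ of $M$, that is dual to a minimal filling measured lamination on a compact hyperbolic surface $\Sigma$. The surface may be non-orientable and may have boundary. The nontrivial point stabilizers in $Q$ are the boundary subgroups.

The action on $Y$ is *indecomposable* [Gu, Proposition 1.25]. This means that any arc is covered by a finite chain of translates of any other arc, with consecutive translates sharing an arc. Consequently:

> $(*)$ If $Y$ shares an arc with a subtree $Y_1$ whose distinct $Q$-translates share no arc, then $Y\subseteq Y_1$.

In particular, surface trees contain no periodic arcs. We use the Rips–Sela structure theorem in the following form.

**Fact 1** (Guirardel [Gu, Theorem 5.1]). *Let a finitely generated torsion-free group act minimally and nontrivially on an $\mathbb R$-tree with trivial arc stabilizers. Suppose it has no splitting over the trivial group relative to a given finite family of elliptic subgroups. Then there is an invariant family of subtrees, no two sharing an arc, such that every arc is covered by finitely many of them. Under its stabilizer, each is either a line with dense orbits or a surface tree.*

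Simplicial parts do not occur in Fact 1, since they would give a free splitting.

A **block** is either a periodic line, or a surface tree $Y$ such that every $g\in M$ for which $gY\cap Y$ contains an arc belongs to $Q$. Distinct blocks share no arc, by $(*)$. So an arc overlaps only countably many blocks. If a block contains one $A$-arc, all its arcs are $A$-arcs.

**Lemma 4.1.** *Every surface tree $Y$, with group $Q$, lies in a block whose group contains $Q$ with finite index.*

*Proof.* Suppose $g\notin Q$ and $J,gJ\subset Y$ for some arc $J$. The group $P=\langle Q,g\rangle$ acts minimally on the tree $PY$. This tree has no periodic arcs, so its arc stabilizers are trivial.

We claim that $P$ does not split freely relative to the boundary subgroups of $Q$. The group $Q$ has no such splitting, so otherwise $P=P_1*P_2$ with $Q\le P_1$ and $P_2\neq1$. Remove any initial and final $P_1$-syllables of $g$. All nonzero powers of the result begin and end with $P_2$-syllables. It follows that $P=Q*\langle g\rangle$.

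We contradict this by a growth argument, familiar from work of Levitt and Gaboriau. Cover $gJ$ by finitely many $Q$-translates of each of two disjoint subarcs of $J$. This gives a finite set $\Phi\subset Q$ such that, for every $x\in J$, two different $q\in\Phi$ satisfy $qgx\in J$. Choose $x$ with trivial $P$-stabilizer; only countably many points are excluded. In $n$ steps we reach at least $2^n$ different points of $J$. But the finitely many partial maps $qg:J\to J$ extend to isometries of $\mathbb R$, and these generate a group of polynomial growth. This proves the claim.

Apply Fact 1. By $(*)$, $Y$ lies in one of the resulting subtrees. Both $Q$ and $g$ preserve that subtree, so it equals $PY$, which is therefore a surface tree for $P$. The boundary subgroups of $Q$ are elliptic, hence peripheral in $P$. A noncyclic finitely generated subgroup of infinite index in a surface group splits freely relative to its peripheral subgroups. So $[P:Q]$ is finite and $|\chi(P)|<|\chi(Q)|$. Iterating, we reach a block. ∎

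**Lemma 4.2.** *Let $Q$ be the group of a surface tree and let $t>0$. There are automorphisms $\alpha_n$ of $Q$, acting by conjugation on each boundary subgroup, such that $\|\alpha_n(q)\|\to t\|q\|$ for all $q\in Q$.*

*Proof.* Let $\mathcal L$ be the lamination, and let $\mathcal{ML}^+$ be the space of measured laminations without one-sided closed leaves. By [EGPS, Theorems 1.2 and 1.4], both the weighted two-sided curves and the mapping class group orbit of $\mathcal L$ are dense in $\mathcal{ML}^+$. The orientable case of the orbit theorem is due to Lindenstrauss and Mirzakhani. The surfaces excluded in [EGPS] carry no minimal filling lamination.

Let $\Pi$ be the finite-index subgroup preserving each oriented boundary component. Some sequence in the orbit of $\mathcal L$ tends to $0$. Passing to one coset gives $\mathcal L_n\in\Pi\mathcal L$ with $\mathcal L_n\to0$. For a two-sided curve $\gamma$ and any essential simple curve $\beta$, Ivanov's inequality [EGPS, §2] gives
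$$\big|\,i(D_\gamma^m\mathcal L_n,\beta)-m\,i(\mathcal L_n,\gamma)\,i(\gamma,\beta)\big|\le 2\,i(\mathcal L_n,\gamma)\,i(\gamma,\beta)+i(\mathcal L_n,\beta),$$
where $D_\gamma$ is a Dehn twist and $m\ge0$. Since $0<i(\mathcal L_n,\gamma)\to0$, suitable twists of $\mathcal L_n$ converge to any given positive multiple of $\gamma$. Hence $t\mathcal L\in\overline{\Pi\mathcal L}$. Translation lengths are intersection numbers with the lamination, so they vary continuously. ∎

**Proposition 4.3.** *For any block $Y$, a $t$-similarity $f:A\to A'$ extends to $A[Y]$.*

*Proof.* We may assume that $Y$ has no $A$-arc. Let $H$ be its stabilizer. We first find a block $Y'$ with no $A'$-arc, an isomorphism $h$ from $H$ to its stabilizer, and an $h$-equivariant homothety $j:Y\to Y'$ of ratio $t$. For each $H$-orbit representative $y\in Y$, we also find frame elements $g_y,g'_y$ at $y,j(y)$ with
$$g_y'^{-1}h(q)g'_y=g_y^{-1}qg_y\qquad(q\in H_y).\tag{4.1}$$

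*Periodic case.* Translate $Y$ so that it contains $o$. Take $Y'=Y$, let $h$ multiply the factor $\mathbb R$ of Lemma 2.3(2) by $t$, and put $g_o=g'_o=1$. Let $v\neq1$ fix $Y$. Then $Y$ contains an $A$-arc exactly when some element of $A\setminus V$ commutes with $v$. Since $f$ fixes $V$, the line contains no $A'$-arc.

*Surface case.* Fix a hyperbolic $q_0\in H$. Let $W$ be the countable union of the groups of the surface blocks that overlap generating arcs of $A'$. We seek a homomorphism $h:H\to M$ such that:

* $\|h(q)\|=t\|q\|$ for all $q$;
* $h(q)$ is conjugate to $q$ in $\mathbb G$ for every boundary element $q$;
* if $q$ is hyperbolic and not an $m$-th power in $H$, then $h(q)$ is not an $m$-th power in $\mathbb G$;
* $h(q_0)$ is not conjugate to an element of $W$.

Consider finitely many of the corresponding internal conditions. Choose $t'$ close to $t$ so that $t'\|q_0\|$ differs from the translation lengths of the elements of $W$ involved. The automorphisms of Lemma 4.2 for $t'$ eventually satisfy these conditions. For the third condition, note that a root of a hyperbolic element of $H$ lies in $M$ and preserves its axis, so it lies in $H$.

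After conjugation in $M$, the images of the generators have uniformly bounded length $\ell$. Indeed, in a tree the least joint displacement is controlled by the translation lengths of the generators and their pairwise products. Saturation now gives $h$.

By [CM], the length function determines the minimal tree $Y'$ of $h(H)$. This gives $j$, and shows that $h$ is injective. By Lemma 4.1, $h(H)$ has finite index in the group $H'$ of a block. If $H'\ne h(H)$, take a hyperbolic $r\in H'\setminus h(H)$ and write $r^m=h(q)$. The third condition gives $q=q_1^m$. Uniqueness of roots in $H'$ then gives $r=h(q_1)$, a contradiction.

So $Y'$ is a block. By the fourth condition it has no $A'$-arc. The second condition and Lemma 2.3(3) give (4.1).

*Conclusion in both cases.* Write each point of $Y$ as $qy$, with $y$ a representative and one chosen $q\in H$. Frame it by $qg_y$ and its image by $h(q)g'_y$. By (4.1),
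$$g_{qy}^{-1}\,q\,g_y=g_{qy}'^{-1}\,h(q)\,g'_y\qquad\text{for all }q\in H,\ y\in Y.$$
A relation $p(y,z)=v\,p(y_1,z_1)\,v'$ says that
$$g_yvg_{y_1}^{-1}=g_zv'^{-1}g_{z_1}^{-1}.$$
This element carries $[y_1,z_1]$ to $[y,z]$, so it belongs to $H$. The preceding identity transfers the relation to $Y'$, and the converse is symmetric. There are no nontrivial relations (P1). Apply Lemma 3.2. ∎

## 5. The extension theorem

Let $f:A\to A'$ be a $t$-similarity, let $u\in M$, and let $I=[o,uo]$ have frame $(u_s)_{s\in I}$. In the next two statements assume:

> $(**)$ Every subarc of $I$ that lies in a block is an $A$-arc.

We need two further results.

**Fact 2** (Imanishi; see [GLP, Theorem 3.1]). *Consider finitely many isometries between closed subintervals of $I$, no composition of which flips an interval. Take orbits under their restrictions to the interiors. Let $E$ be the union of the finite orbits that contain an endpoint of $I$, of a domain, or of a range. Then $I\setminus E$ is a finite disjoint union of invariant open sets $U$ of two kinds. Either every orbit in $U$ is dense in $U$, or $U$ consists of intervals of equal length, each met exactly once by each orbit in $U$.*

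**Fact 3** (Horbez [Ho, Theorem 5.3]). *Let a countable group $P=P_0*\dots*P_r*F_N$ act minimally and nontrivially on an $\mathbb R$-tree with trivial arc stabilizers, with each $P_i$ elliptic. Its length function is a limit of those of simplicial metric $P$-trees that admit equivariant $1$-Lipschitz maps to it. These trees have trivial edge stabilizers, and their nontrivial vertex stabilizers are the conjugates of the $P_i$.*

**Lemma 5.1 (formal solutions).** *Fix a finite set $D\subset I$ containing the endpoints, and finitely many relations (P1), (P2) between pieces with ends in $D$. After enlarging $D$, call the pieces between consecutive points* elementary. *For every $\eta>0$ there are a finite-rank free group $F$, a homomorphism $\rho:A*F\to M$ fixing $A$, and lifts $\tilde p\in A*F$ of the elementary pieces $p$, such that:*

1. *the corresponding products of lifts satisfy the given relations;*
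2. *each $\tilde p$ is a product of elements of $A$ and letters $z^{\pm1}$ of $F$ whose $\rho$-images have total length at most $\ell(p)+\eta$.*

*Proof.* Each relation (P2) gives a partial isometry of $I$ induced by an element of $M$. Add the identity maps of the intervals between consecutive points of $D$. Apply Fact 2 and add $E$ to $D$.

Cut the relations (P2) at the points of $E$, and the relations (P1) at all points of $D$. This gives true relations of the forms $p=vqv'$ and $p=a$, which imply the original ones. Each involves only one set $U$. We may therefore treat the sets $U$ separately, with different free letters.

*Case 1: $U$ has finite orbits.* Its intervals are elementary, and their pieces have the form $p_i=v_ip^{\pm1}v_i'$ for a single piece $p$. If $p\in A$, lift each piece to itself. Otherwise the arc of $p$ has trivial setwise stabilizer, by $(**)$ and Lemma 2.3. The expressions for the $p_i$ are then unique. So the lifts $\tilde p_i=v_iz^{\pm1}v'_i$, with $\rho(z)=p$, satisfy the relations.

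*Case 2: $U$ has dense orbits and contains an $A$-arc.* Every point of $U$ has a neighborhood that is an $A$-arc. Consider a one-sided germ entering $U$ at a point of $E$. Its orbit contains a germ based in $U$. Otherwise that orbit would be finite, and nearby points of $U$ would have finite orbits. By compactness, all elementary pieces of $U$ lie in $A$. Lift them to themselves.

*Case 3: $U$ has dense orbits and contains no $A$-arc.* Let $V_0\le V$ be nontrivial and finitely generated, and contain the constants of the relations. Let $P$ be generated by $V_0$ and the elementary pieces $p$ of $U$. The $P$-translates of the arcs $[o,po]$ form a tree $T_P$. By $(**)$ and Lemma 4.1, it shares no arc with a periodic line or a surface tree. So its arc stabilizers are trivial. By Lemma 2.3(4), it contains no line with dense orbits.

Take a Grushko decomposition $P=P_0*\dots*P_r*F_N$ relative to $V_0\le P_0$. By Fact 1, each $P_i$ is elliptic. Apply Fact 3 to the minimal subtree of $T_P$, obtaining a simplicial tree $S$ and a map $j:S\to T_P$. The vertex $\tilde o$ fixed by $V_0$ maps to $o$.

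For $1\ne v\in V_0$, the translation length of $v\cdot pvp^{-1}$ is twice the displacement of the base point by $p$, in either tree. So we can arrange $d_S(\tilde o,p\tilde o)\le\ell(p)+\eta$ for all the elementary pieces.

For each vertex $x$ of $S$ choose $g_x\in M$ with $g_xo=j(x)$ and $g_{\tilde o}=1$. Put $\omega(a,x)=g_{ax}^{-1}ag_x\in V$ for $a\in P$. For each edge orbit, choose a representative $(x,y)$ and a letter $z$, and set $\rho(z)=g_x^{-1}g_y$. Label the edge $a(x,y)$ by $\omega(a,x)\,z\,\omega(a,y)^{-1}$, and its reverse by the inverse. Define
$$\sigma(a)=(\text{label of }[\tilde o,a\tilde o])\cdot\omega(a,\tilde o).$$
The identity $\omega(aa',x)=\omega(a,a'x)\,\omega(a',x)$ shows that $\sigma:P\to V*F$ is a homomorphism. It fixes $V_0$ and satisfies $\rho\sigma=\mathrm{id}$. So the lifts $\sigma(p)$ satisfy (1). They satisfy (2) because $j$ is $1$-Lipschitz. ∎

For $p,q\in M$ put
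$$\Delta(p,q)=\inf\{\ell(g)+\ell(g'):q=gpg'\}.$$
By saturation, $\Delta(p,q)=0$ exactly when $q\in VpV$.

Introduce unknowns $x_s$ for $s\in I$, with $x_o=1$. For a piece $p=u_s^{-1}u_{s'}$ of $I$, write $p'=x_s^{-1}x_{s'}$. For a piece $q$ of a generating arc of $A$, write $q'=f(q)$. Consider the following conditions.

* **(a)** The elements $p'$ satisfy the relations (P1), (P2) of $I$, with $f$ applied to the constants.
* **(b)** $\ell(p')=t\,\ell(p)$ for each piece $p$ of $I$.
* **(c)** $\Delta(p',q')\ge t\min\{\Delta(p,q),\ell(p)\}$, for $p$ a piece of $I$ and $q$ a piece of $I$ or of a generating arc of $A$.

By $(**)$, a piece of $I$ outside $A$ is not periodic. So $v,v'$ in a relation (P2) are determined by $p,q$. Thus (a)–(c) amount to at most $\mathfrak c$ internal conditions.

**Proposition 5.2.**

1. *Every finite subset of these conditions has a solution in $A'[e]$, for some finite family $e$ generic over $A'$.*
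2. *Every solution of all the conditions defines an extension of $f$ to a $t$-similarity on $A[u]$, with $u_s\mapsto x_s$.*

*Proof.* (1) Apply Lemma 5.1 to the points and relations involved. Let $z_1,\dots,z_m$ be the basis of $F$. Choose $e_1,\dots,e_m$ generic over $A'$, with $\ell(e_i)$ slightly larger than $t\,\ell(\rho(z_i))$. Map $A*F$ to $A'[e]$ by $f$ and $z_i\mapsto e_i$, and let $x_s$ be the image of the lift of $u_s$. Then (a) holds, and $\ell(p')\le t\,\ell(p)$ up to an arbitrarily small error.

Using (3.1), define $\kappa:A'[e]\to M$ as follows. On $A'$ it is $f^{-1}$. It sends the frame of $[o,e_io]$ to a frame of $[o,\rho(z_i)o]$, proportionally to length, with $e_i\mapsto\rho(z_i)$. By Lemma 3.1, $\kappa$ multiplies lengths by at most $1/t$. Since $\kappa(p')=p$, we get $\ell(p')\ge t\,\ell(p)$. This gives (b) to the required accuracy.

For (c), suppose $q'=gp'g'$ with $\ell(g)+\ell(g')<\ell(p')$. Then $[o,q'o]$ meets $g[o,p'o]$. By convexity, $g$ lies in $A'[e]$, and hence so does $g'$. Applying $\kappa$ gives $t\,\Delta(p,q)\le\ell(g)+\ell(g')$.

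(2) By (b), the $x_s$ frame a homothetic copy of $I$. By (c), for nondegenerate pieces,
$$p'\in Vq'V\ \Longrightarrow\ p\in VqV.\tag{5.1}$$
We check that the copy has no additional relations.

Suppose $p'\in A'$. By Lemma 3.1, it subdivides into pieces lying in double cosets $Vq'V$, with $q$ a piece of a generating arc of $A$. Then (5.1) gives $p\in A$, and (a) gives $p'=f(p)$.

Suppose the arc of $p'$ is periodic. Its initial and terminal subarcs of any equal length are translates of each other. By (5.1), the same holds for $p$. Lemma 2.3(4) shows that $p$ is periodic, so $p\in A$.

Finally, suppose $p'=vq'v'$ with $p'\notin A'$. By (5.1), $p=v_1qv_1'$ for some $v_1,v_1'\in V$, and (a) gives $p'=v_1q'v_1'$. Since $p'$ is not periodic, $v=v_1$ and $v'=v_1'$. Now apply Lemma 3.2. ∎

**Theorem 5.3.** *Every $t$-similarity extends to one whose domain contains any given $u\in M$, and likewise for the range. Consequently, similarities preserve the truth in $M$ of all formulas.*

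*Proof.* Apply Proposition 4.3 successively to the countably many blocks overlapping $[o,uo]$, and take the union. Now $(**)$ holds, so Proposition 5.2 and saturation give the extension. For the range, use the inverse similarity. The $t$-similarities thus form a back-and-forth system. ∎

**Theorem 5.4 (short witnesses).** *If $\mathbb G$ is $\lambda$-tame, then $M_\nu\prec\mathbb G$ for every $\nu\ge\lambda$.*

*Proof.* We induct on formulas, for all $\nu$ simultaneously. The only nontrivial step is the following. Let $y$ be a tuple in $M_\nu$ with $\mathbb G\models\exists u\,\varphi(y,u)$; we must find a witness in $M_\nu$.

The set of witnesses is internal, so it has an element $u$ of least length $\mu$. Suppose $\mu\gg\nu$, and work at scale $\mu$. Then $y$ lies in $V$, and $M_\mu\models\varphi(y,u)$ by induction. The identity of $V$ is a $\frac12$-similarity. Extend it to a $\frac12$-similarity $f$ defined at $u$. By Theorem 5.3, $M_\mu\models\varphi(y,f(u))$, so $\mathbb G\models\varphi(y,f(u))$ by induction. But $\ell(f(u))=\frac12$, which contradicts minimality. ∎

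## 6. Generic quotients

Let $\Gamma$ be non-elementary, torsion-free and hyperbolic. Let $\mathbb G={}^*\Gamma$, let $\mu$ be infinite, and let $R=(R_1,\dots,R_k)$ be generic in $M$. Let $\pi:\mathbb G\to\bar{\mathbb G}$ be the quotient by the internal normal closure of $R$, with the quotient word metric. Put $N=M\cap\ker\pi$.

By genericity, $R_i$ has an axis $\Lambda_i\subset T$ through $o$. Moreover,
$$g\Lambda_i\cap\Lambda_j\text{ contains an arc}\ \Longrightarrow\ i=j\text{ and }g\in\langle R_i\rangle.\tag{6.1}$$
So each $R_i$ generates its centralizer. Also, the pieces, in the sense of small cancellation, of shortest conjugates of the $R_i$ have length $\ll\mu$. These words therefore satisfy Olshanskii's condition $C_1$ for every standard choice of parameters.

**Fact 4** ([Ol, Lemmas 6.6 and 7.2], [OOS, Lemma 4.6]). *Given $\Gamma$ and $\eta>0$, the following holds for finitely many relators that generate their centralizers and satisfy $C_1$ with sufficiently strong parameters. The quotient is torsion-free, and its Cayley graph is $4L$-hyperbolic, where $L$ is the greatest relator length. Every geodesic representing a nontrivial element of the kernel fellow-travels, at distance bounded in terms of $\Gamma$, with at least the fraction $1-\eta$ of some cyclic relator.*

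Call an arc of length $\ell(R_i)$ in a translate of $\Lambda_i$ a *cycle*. Let $\eta\to0$ in Fact 4. An arc has long overlaps with only finitely many of these axes, so we obtain:
$$\text{for }1\ne n\in N\text{ and }x\in T,\text{ the segment }[x,nx]\text{ contains a cycle.}\tag{6.2}$$
In particular, $\pi$ is injective on $V$.

**Lemma 6.1.** *If a convex subgroup $B$ contains $R$, then $B\cap N$ is the normal closure of $R$ in $B$.*

*Proof.* Let $1\ne n\in B\cap N$. Then $[o,no]$ contains a cycle on some $h\Lambda_i$. So $hBo$ meets $Bo$, and $h\in B$. Multiplying $n$ by the appropriate $hR_i^{\pm1}h^{-1}$ decreases its length by at least $\ell(R_i)$. Iterate. ∎

**Lemma 6.2.** *The group $\bar{\mathbb G}$ is $\mu$-tame. For $1\ne a\in\Gamma$, the centralizer of $\pi(a)$ is the image of the centralizer of $a$.*

*Proof.* Fact 4 and injectivity on $V$ give (T1) and (T2).

*The cone.* The cone of $\bar{\mathbb G}$ at scale $\mu$ is $\bar T=N\backslash T$. By (6.2), the map $T\to\bar T$ is a locally isometric covering, and every embedded circle in $\bar T$ is the image of a cycle.

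Call an interior point of an embedded arc a *joint* if no neighborhood of it in the arc lies in an embedded circle. A joint separates the ends of the arc. By (6.1), a geodesic without joints lifts into a single translate of some $\Lambda_i$, so it has length at most $\ell(R_i)/2$. A periodic line shares no arc with these axes. It therefore embeds in $\bar T$, all its points are joints, and its image is geodesic.

*Fixed points.* Suppose $1\ne v\in V$ and $\pi(v)$ fixes $\bar p\neq\bar o$. Lift a geodesic $[\bar o,\bar p]$ to $[o,p]$. We claim that $v$ fixes $p$.

Otherwise $[p,vp]=[p,m]\cup v[m,p]$, where $m\in[o,p]$ is fixed by $v$. This arc contains a cycle, and each of its two halves contains at most half of the cycle. So $v$ maps one half of the cycle onto the other and fixes its midpoint. This contradicts (6.1).

*Verification of (T3).* Let $g\ne1$ move $x,y$ by $O(\mu)$, where $d(x,y)\gg\mu$. Take any $z\in[x,y]$ at distance $\gg\mu$ from both ends, and translate $z$ to $o$. The segment gives a geodesic line $\gamma\subset\bar T$, which $g$ moves by a bounded amount.

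Let $J$ be the set of points lying on every geodesic line at bounded distance from $\gamma$. It contains the joints of $\gamma$, so it is unbounded in both directions. The element $g$ preserves $J$ and acts on it as a translation of $\gamma$.

If this translation is zero, move the base point into $J$. By the claim, $g$ then lifts to an element fixing a periodic line, and an internal power of $g$ translates the geodesic image of that line. In either case, some power of $g$ lies in $\pi(M)$ and has positive stable length in $\bar T$. Since $\bar{\mathbb G}$ is $O(\mu)$-hyperbolic, $z$ is within $O(\mu)$ of the axis of $g$. This holds for every such $z$, hence also for $x$ and $y$.

By the claim, elements fixing $J$ pointwise commute with each other. Given two elements $g,h$ as in (T3), the commutator $w=[g,h]$ and its conjugates by $g,h$ fix $J$ pointwise. If $w\ne1$, then $g,h\in E(w)$, a contradiction.

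*Centralizers.* The periodic line of $a$ shows that the axis of $\pi(a)$ passes within $O(\mu)$ of $o$. So a generator $r$ of its centralizer lies in $\pi(M)$. Since $\pi(a)$ fixes $r\bar o$, the claim gives $r=\pi(a_1v)$ with $a_1\in E(a)$ and $v\in V$. Injectivity on $V$ gives $v\in E(a)$. ∎

## 7. Lifting formulas to generic points

We treat two situations together. In the first, $G$ is torsion-free and acylindrically hyperbolic, $R$ is empty, and $\pi$ is the identity of $\bar{\mathbb G}=\mathbb G={}^*G$. In the second, $G=\Gamma$, and $R$ and $\pi$ are as in §6.

Take $\mu$ to be an infinite hyperinteger, and let $\mathbb F$ be as in Lemma 2.2. Theorem 5.4 gives
$$\pi(M)\prec\bar{\mathbb G},\qquad M*F({}^*Z)\prec\mathbb F.\tag{7.1}$$
Here $M*F({}^*Z)$ is the ordinary free product. It consists exactly of the elements of length $O(\mu)$, because each letter of ${}^*Z$ has length $\mu$.

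A **chart** consists of a small convex $A$, a finite family $e$ such that $(R,e)$ is generic over $A$, and a homomorphism
$$\theta:A[R,e]=A*F(\Omega)\longrightarrow\mathbb F.$$
We require that $\theta$ fixes $A$, kills each $R_i$, and sends the other elements of $\Omega$ to distinct letters of ${}^*Z$. Since $|{}^*Z|>\mathfrak c$, the map $\theta$ extends whenever $A$ or $e$ is enlarged with genericity preserved.

**Proposition 7.1.** *For every formula $\varphi$, every chart, and every tuple $y$ in $A[R,e]$,*
$$\bar{\mathbb G}\models\varphi(\pi y)\iff\mathbb F\models\varphi(\theta y).$$

*Proof.* We induct on $\varphi$, for all charts simultaneously. By Lemma 6.1, $\pi$ and $\theta$ have the same kernel on $A[R,e]$. This settles atomic formulas. Boolean connectives are immediate, so consider $\exists u\,\varphi(y,u)$.

($\Rightarrow$) By (7.1), there is $u\in M$ with $\bar{\mathbb G}\models\varphi(\pi y,\pi u)$. Enlarge $A$ by all blocks overlapping $[o,uo]$. Every arc of a block overlaps a nontrivial translate of itself, so generic arcs contain no such arc. Hence $(R,e)$ is still generic over $A$.

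Put $B=A[R,e]$, and consider conditions (a)–(c) for the identity of $B$, with $t=1$. By Proposition 5.2(2), each solution gives a $1$-similarity fixing $B$ and sending $u$ to $x=x_{uo}$.

By Lemma 6.1 and Theorem 5.3, the $1$-similarities fixing $R$ induce a back-and-forth system on $\pi(M)$. So every solution satisfies the internal condition $\bar{\mathbb G}\models\varphi(\pi y,\pi x)$. By saturation, finitely many of the conditions already imply it.

By Proposition 5.2(1), it therefore holds for some $x\in B[e']$, with $e'$ generic over $B$. Extend the chart by $e'$. By induction, $\mathbb F\models\varphi(\theta y,\theta x)$.

($\Leftarrow$) By (7.1), there is a witness $w(a,z)$, where $w$ is a finite word, $a$ is a tuple in $M$, and $z$ is a tuple in ${}^*Z$. We first move $a$ away from $(R,e)$.

Choose $(R',e')$ generic over $A[a]$, with the same lengths as $(R,e)$. There is a $1$-similarity fixing $A$ and sending $(R',e')$ to $(R,e)$. Extend it to a similarity $f$ defined at $a$. Then $(R,e)$ is generic over $A[f(a)]$.

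Similarities, extended by the identity on ${}^*Z$, form a back-and-forth system on $M*F({}^*Z)$. The extension of $f$ fixes $\theta y$. By (7.1), $w(f(a),z)$ is also a witness.

Enlarge $A$ to $A[f(a)]$. For each letter of $z$ not yet used by the chart, add a generic element and map it to that letter. Then $w(f(a),z)=\theta x$ for some $x$ in the enlarged chart. By induction, $\bar{\mathbb G}\models\varphi(\pi y,\pi x)$. ∎

**Proof of Theorem A.** Take $R$ and $e$ empty and $A=V$, which contains $G$. Proposition 7.1 and transfer give $G\prec G*F(Z)$. For finite $n$, apply this to both $G$ and $G*F_n$. Both are elementary subgroups of $G*F_n*F(Z)$, so $G\prec G*F_n$. ∎

**Proof of Theorem B.** If no $\varepsilon$ works, transfer gives a counterexample $R$ with $\varepsilon$ infinitesimal. This family is generic at scale $\mu=|R_1|$. By Theorem A, $\varphi$ holds in $\mathbb F$. Its parameters lie in $V$, so Proposition 7.1 shows that it holds in $\bar{\mathbb G}$. This is a contradiction. ∎

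## 8. Proof of Theorem C

We follow Olshanskii's construction of Tarski monsters and protect formulas along the way, as in [CFH].

**One step.** Let $\Gamma$ be non-elementary, torsion-free and hyperbolic. Let $s,b,c\in\Gamma$ with $[b,c]\ne1$. We claim there is a non-elementary torsion-free hyperbolic quotient $\bar\Gamma$ such that:

* the image of $s$ lies in the image of $\langle b,c\rangle$;
* finitely many prescribed sentences with parameters pass from $\Gamma$ to $\bar\Gamma$, and from $\Gamma*\mathbb Z$ to $\bar\Gamma*\mathbb Z$;
* finitely many prescribed nontrivial elements survive, and their new centralizers are the images of the old ones.

By Lemma 3.3, choose $e\in{}^*\langle b,c\rangle$ that is generic in ${}^*(\Gamma*\mathbb Z)$ at some infinite scale. Then $R=s^{-1}e$ is generic in both ${}^*\Gamma$ and ${}^*(\Gamma*\mathbb Z)$. Apply Theorem B to both groups and Lemma 6.2 to $\Gamma$. Transfer gives a standard relator with the required properties.

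**The limit.** Start with the given group $\Gamma_0$. Enumerate its elements and triples, all sentences with parameters in $\Gamma_0$ or $\Gamma_0*\mathbb Z$, and all formulas $\psi(x;y)$. Construct $\Gamma_0\twoheadrightarrow\Gamma_1\twoheadrightarrow\cdots$ while keeping a growing finite list of data that is protected at all later stages. At stage $n$, do the following.

1. Protect the truth value of the $n$-th sentence in $\Gamma_n$, and that of the $n$-th sentence in $\Gamma_n*\mathbb Z$. If either is a true sentence $\exists x\,\chi(x)$, also protect $\chi(a)$ for a witness $a$.
2. If the $n$-th element is nontrivial, protect it and its centralizer.
3. Torsion-free hyperbolic groups are stable [S3]. So for the $n$-th formula $\psi$ there is an $m$ such that $\Gamma_n$ has no tuples $a_i,b_i$, $1\le i\le m$, with $\psi(a_i;b_j)\Leftrightarrow i<j$. Protect this sentence.
4. If the $n$-th triple $(s,b,c)$ has $[b,c]\ne1$ in $\Gamma_n$, apply the step above to obtain $\Gamma_{n+1}$. Otherwise put $\Gamma_{n+1}=\Gamma_n$.

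Let $G$ be the direct limit. Then $G*\mathbb Z$ is the direct limit of the groups $\Gamma_n*\mathbb Z$.

Every sentence has an eventual truth value, and every eventually true sentence $\exists x\,\chi(x)$ has a permanent witness. By induction on formulas, a sentence with parameters holds in $G$ exactly when it holds in almost all $\Gamma_n$. The same is true for $G*\mathbb Z$ and the groups $\Gamma_n*\mathbb Z$.

Since $\Gamma_n\prec\Gamma_n*\mathbb Z$ for every $n$, we obtain $G\prec G*\mathbb Z$. The group $G$ is non-abelian and torsion-free. By (3), it is stable.

By (4), any two noncommuting elements generate $G$, so its proper subgroups are abelian. By (2), centralizers of nontrivial elements are cyclic, so its proper subgroups are cyclic.

Finally, a proper nontrivial normal subgroup would be infinite cyclic, with a cyclic centralizer of index at most two. Then $G$ would be torsion-free and virtually cyclic, hence abelian. So $G$ is simple. ∎
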